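\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hit}{Hit}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Integer points of the moduli space of Hitchin representations]{Integer points of the moduli space of unmarked Hitchin representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

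\begin{abstract}
For every $n\geq 3$ and every $g\geq 2$, we construct Hitchin representations of the closed surface of genus $g$ into $\SL(n,\Z)$. They are Zariski dense and form infinitely many mapping class group orbits. This proves Burger's conjecture on integer points for $\SL(n)$ in every genus. We show that the number of integer points of area at most $t$ in the moduli space is at most $e^{C\sqrt t}$. For convex $\RP^2$ structures this is the right order of growth, although the Goldman volume of the same subset grows polynomially.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Sun20}, Sun looked for an analog of Mirzakhani's volumes for the moduli space
\[\mathcal{H}_n(S_{g,0}):=\Hit_n(S_{g,0})/\mathrm{Mod}(S_{g,0})\]
of unmarked Hitchin representations and for its versions with boundary. He worked with $n=3$, where this is the moduli space of unmarked convex $\RP^2$ structures. Since the total Goldman volume is infinite, he proposed to exhaust the space by the subsets $\mathcal{AH}^t$ on which an area is at most $t$. Polynomial upper bounds for their volumes were then obtained by Li, Liu, Su and Sun (see \cite{Cao26}), and Cao \cite{Cao26} computed the volumes exactly for the Blaschke area.

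The arithmetic counterpart of a volume is a number of integer points. An \emph{integer point} of $\mathcal{H}_n(S_{g,0})$ is the class of a Hitchin representation with image in $\SL(n,\Z)$. There are none for $n=2$, because $\SL(2,\Z)$ is virtually free. In 2015, Burger conjectured that there are infinitely many in higher rank (see \cite{Kim26}), and Wienhard \cite{W18} asked to count them with respect to a height function. In this paper we prove the conjecture for $\SL(n)$, and we count using the area as the height.

The first examples, for $n=3$, are due to Kac and Vinberg \cite{KV67}. Infinite families were found from triangle groups by Long--Reid--Thistlethwaite \cite{LRT11} for $n=3$ and by Long--Thistlethwaite \cite{LT18} for $n=4,5$. For odd $n$ and suitable genera, they are obtained by bending a cocompact arithmetic Fuchsian group. See Burger--Labourie--Wienhard (reported in \cite{W18}), Long--Thistlethwaite \cite{LT24}, Zshornack \cite{Zs22} and Audibert \cite{Au22}. For even $n$, such a Fuchsian group lands in a quaternionic lattice and not in $\SL(n,\Z)$, so there is nothing to bend. To our knowledge, no integer point was known in any genus for any even $n\geq 6$. Zariski dense surface subgroups of every $\SL(n,\Z)$, $n\geq3$, were constructed from reflection groups in \cite{ADLM25}, without the Hitchin property.

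\begin{thm}[Main Theorem \ref{thm:main}]
For every $n\geq 3$ and $g\geq 2$, there are infinitely many mapping class group orbits of Zariski dense Hitchin representations $\pi_1(S_{g,0})\to\SL(n,\Z)$.
\end{thm}

The main step is to prescribe all the boundary lengths of a pair of pants over $\Z$. We call a monic polynomial of degree $n$ in $\Z[z]$ \emph{admissible} if it has $n$ distinct positive roots with product $1$.

\begin{thm}[Theorem \ref{thm:pants}]
Let $n\geq3$, and let $\chi_0,\chi_1,\chi_\infty$ be admissible with $\chi_0(1)=\chi_1(1)=0$. There is a Hitchin representation $\pi_1(S_{0,3})\to\SL(n,\Z)$ whose boundary monodromies, up to sign, have these characteristic polynomials.
\end{thm}

Let $N_{n,g}(t)$ be the number of integer points in the subset $\mathcal{AH}^t_n(S_{g,0})$ of area at most $t$ (Definition \ref{defn:area}). By the main theorem, it tends to infinity with $t$.

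\begin{thm}[Theorem \ref{thm:count}]
For large $t$ we have $N_{n,g}(t)\leq e^{C\sqrt t}$ and $N_{3,g}(t)\geq e^{c\sqrt t}$, where $c,C>0$ depend only on $n$ and $g$.
\end{thm}

The proof of the main theorem rests on two constructions.
\begin{enumerate}
\item (Proposition \ref{prop:rank}) We present the representation $\Sym^{n-1}\R^2$ of a cusped pair of pants by generators and local relations, indexed by a Voronoi diagram of order $n-1$. The relations can be deformed independently without changing the rank. We deform them until they are integral, and the relations at the cusps prescribe the boundary eigenvalues.
\item (Lemma \ref{lem:unit}) To double the pair of pants over $\Z$, each boundary monodromy needs to commute with an element of $\GL(n,\Z)$ whose eigenvalues alternate in sign. Characteristic polynomials of Jacobi matrices provide such elements.
\end{enumerate}
Higher rank enters because a loxodromic element of $\SL(n,\R)$ can have the eigenvalue $1$ when $n\geq 3$. A geodesic boundary component can then play the role of a cusp.

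The first construction borrows from several sources: the cell decompositions of Epstein and Penner \cite{EP88}, the gluing of positive Grassmannians along a planar graph by Postnikov \cite{Pos18}, the vector-relation configurations of \cite{AGPR}, and the treatment of prescribed traces in rank one by Chekhov and Shapiro \cite{CS14}. The doubling is that of Labourie and McShane \cite[Section 9]{LM09}. The proofs do not use the results of \cite{Sun20}.

Two questions remain open:
\begin{enumerate}
\item Does the lower bound $N_{n,g}(t)\geq e^{c\sqrt t}$ hold for every $n$?
\item Does every $\mathrm{Sp}(2k,\Z)$ with $k\geq 3$ contain the image of a Hitchin representation? Our deformations do not preserve a symplectic form.
\end{enumerate}

\section{Hitchin representations of surfaces}

We recall the facts that we need for closed surfaces, and then we explain how to double a pair of pants. We write $S_{g,m}$ for the oriented surface of genus $g$ with $m$ holes. Throughout,
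\[n\geq 3,\qquad d:=n-1,\qquad \sigma:=(-1)^d.\]

\subsection{Closed surfaces}
An element of $\SL(n,\R)$ is \emph{loxodromic} if its eigenvalues are real, distinct and of the same sign. A representation is \emph{$n$-Fuchsian} if it is $\Sym^d$ of a lift of the holonomy of a compact hyperbolic surface, possibly with geodesic boundary.

\begin{defn}[Hitchin component]
For $g\geq 2$, the space $\Hit_n(S_{g,0})$ consists of the conjugacy classes of representations $\pi_1(S_{g,0})\to\PGL(n,\R)$ that can be deformed to an $n$-Fuchsian one. A representation into $\GL(n,\R)$ is Hitchin if its projectivization is.
\end{defn}

\begin{thm}\label{thm:facts}
Let $\rho:\pi_1(S_{g,0})\to\SL(n,\R)$ be Hitchin.
\begin{enumerate}
\item \cite{Lab06} For $\gamma\neq1$, the matrix $\rho(\gamma)$ is loxodromic. Its length is the logarithm of the largest ratio of two of its eigenvalues. Only finitely many conjugacy classes have length below a given bound.
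\item \cite{Lab06,FG06} If $\gamma$ and $\delta$ do not commute, then the attracting line of $\rho(\delta)$ lies in no proper $\rho(\gamma)$-invariant subspace, and the repelling hyperplane of $\rho(\delta)$ contains no eigenline of $\rho(\gamma)$.
\item (Guichard, see \cite{Sam24}) If $\rho$ is not Zariski dense, then the spectrum of every $\rho(\gamma)$ is invariant under inversion.
\end{enumerate}
\end{thm}

By (2), the restriction of $\rho$ to an essential pair of pants is irreducible and has trivial centralizer in $\PGL(n,\R)$.

\subsection{Pair of pants}
We identify $\pi_1(S_{0,3})$ with the free group $\Gamma\subset\SL(2,\Z)$ generated by the peripheral elements
\[\gamma_0=\begin{pmatrix}1&0\\2&1\end{pmatrix},\qquad
\gamma_1=\begin{pmatrix}3&-2\\2&-1\end{pmatrix},\qquad
\gamma_\infty=(\gamma_1\gamma_0)^{-1}=\begin{pmatrix}-1&2\\0&-1\end{pmatrix}.\]
It maps isomorphically onto the principal congruence subgroup of level $2$ of $\mathrm{PSL}(2,\Z)$. It has three orbits on $\Q\cup\{\infty\}$, those of $c=0,1,\infty$, and the stabilizer of $c$ is $\langle\gamma_c\rangle$. The matrices $\gamma_0$ and $\gamma_1$ fix the vectors $(0,1)$ and $(1,1)$ respectively. Let $\iota:=\Sym^d:\Gamma\to\SL(n,\R)$. Then $\iota(\gamma_0)$, $\iota(\gamma_1)$ and $\sigma\iota(\gamma_\infty)$ are regular unipotent.

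\begin{defn}[Hitchin pair of pants, \cite{LM09}]
A representation $\Gamma\to\SL(n,\R)$ has \emph{loxodromic boundary} if the images of $\gamma_0,\gamma_1,\gamma_\infty$ are loxodromic. It is \emph{Hitchin} if it is joined to an $n$-Fuchsian representation by a path of representations with loxodromic boundary.
\end{defn}

\begin{lem}[Opening the cusps]\label{lem:open}
Every representation with loxodromic boundary that is close enough to $\iota$ is Hitchin.
\end{lem}
\begin{proof}
Let $\Phi(\rho)\in(\R^{n-1})^3$ record the characteristic polynomials of $\rho(\gamma_0)$, $\rho(\gamma_1)$ and $\sigma\rho(\gamma_\infty)$. For a regular matrix $A$, the derivative of the characteristic polynomial identifies $\mathfrak{sl}_n/(1-\mathrm{Ad}A)\mathfrak{sl}_n$ with $\R^{n-1}$. Thus $d\Phi$ at $\iota$ is given by the restriction
\[H^1(S_{0,3};\mathfrak{sl}_n)\to H^1(\partial S_{0,3};\mathfrak{sl}_n).\]
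This map is onto, because $H^2(S_{0,3},\partial S_{0,3};\mathfrak{sl}_n)\cong H_0(S_{0,3};\mathfrak{sl}_n)=0$ by irreducibility of $\iota$.

Hence $\iota$ has a neighborhood $V^3\times(\text{ball})$ on which $\Phi$ is the projection. We may take for $V$ the set of polynomials all of whose complex roots $\lambda$ satisfy $|\log\lambda|<\eta$, with $\eta$ small. The polynomials in $V$ with distinct positive roots form a connected set, since the ordered logarithms of their roots range over a convex set. So the representations with loxodromic boundary in this neighborhood form a path connected set. It contains the $n$-Fuchsian representations with short boundary that are close to $\iota$.
\end{proof}

Let $A$ be loxodromic, and order its eigenlines by decreasing modulus of the eigenvalues. A real matrix $J$ is \emph{alternating for $A$} if it commutes with $A$ and its eigenvalues on these lines have the signs $+,-,+,-,\ldots$

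\begin{lem}[Doubling]\label{lem:double}
Let $\rho:\Gamma\to\SL(n,\Z)$ be Hitchin. For $c=0,1,\infty$, let $J_c\in\GL(n,\Z)$ be alternating for $\rho(\gamma_c)$. Glue two copies of the local system $\rho$ along the boundary circles by the maps $J_c$. The resulting local system on the double $S_{2,0}$ has Hitchin monodromy contained in $\SL(n,\Z)$.
\end{lem}
\begin{proof}
The three $J_c$ have the same determinant $\pm1$, and a closed loop passes from one pair of pants to the other an even number of times. So the monodromy lies in $\SL(n,\Z)$.

Deform each $J_c$ through alternating real matrices to the one with eigenvalues $\pm1$. Then deform $\rho$ to an $n$-Fuchsian representation through representations with loxodromic boundary, letting these involutions follow the eigenlines. At the end, $J_c$ is $\Sym^d$ of the reflection in the axis of $\gamma_c$. We have thus reached the $n$-Fuchsian representation of the doubled hyperbolic surface.
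\end{proof}

\section{Higher order Voronoi diagram}

In this section we build a $\Gamma$-invariant scheme of generators and relations that always defines a module of rank $n$.

\subsection{Cells and nodes}
Let $\F\subset\RP^1$ be the set of reduced fractions $x=a/b$ with $b$ odd. It is the union of the $\Gamma$-orbits of $0$ and $1$. It is dense, and $\infty\notin\F$. For a real quadratic form $q$ on $\R^2$, put
\[N_q(x):=\begin{cases}q(a,b)&\text{if $a$ is even,}\\ 2q(a,b)&\text{if $a$ is odd,}\end{cases}\]
\[I(q):=\{x\in\F: N_q(x)<1\},\qquad T(q):=\{x\in\F:N_q(x)=1\}.\]
These definitions are $\Gamma$-equivariant. We regard the sign of a quadratic form as a function on the circle $\RP^1$.

\begin{defn}[Cells and nodes]
A \emph{cell} is a subset $K\subset\F$ with $d$ elements such that, for some form $q$, we have $N_q<1$ on $K$ and $N_q>1$ on $\F\setminus K$.

A \emph{node} is a positive semidefinite form $q$ such that
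\[|I(q)|<d<|I(q)|+|T(q)|\quad\text{and}\quad |T(q)|\geq 3.\]
We put $j(q):=d-|I(q)|$. A \emph{window} of $q$ is a set $W$ of $j(q)$ points of $T(q)$ that are consecutive on $\RP^1$. The sets $I(q)\cup W$ are called the \emph{cells at $q$}.
\end{defn}

Lemma \ref{lem:birth} will show that the cells at $q$ are indeed cells. We first describe the degenerate nodes. Direct computation gives the following table, where $i$ runs over $\Z$.
\[\begin{array}{c|c|c|c|c}
c&q_c&I(q_c)&\text{vectors $(a,b)$ of }T(q_c)&j(q_c)\\ \hline
0&a^2/2&\{0\}&(1,2i+1)&d-1\\
1&(a-b)^2&\{1\}&(2i,2i-1)&d-1\\
\infty&b^2&\emptyset&(2i,1)&d
\end{array}\]
At every other point of $\F$ we have $N_{q_c}\geq2$. Each $T(q_c)$ is a bi-infinite sequence accumulating only at $c$, and $\gamma_c$ shifts it by one step. If $q$ is positive definite, then $N_q$ is a strictly convex function of $i$ along this sequence. We call the $\Gamma$-translates of $q_0,q_1,q_\infty$ the \emph{cusp nodes}.

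\begin{lem}\label{lem:cusp}
Let $q$ be positive semidefinite and degenerate. If $I(q)$ is finite and $|I(q)\cup T(q)|\geq2$, then $q$ is a cusp node.
\end{lem}
\begin{proof}
Clearly $q\neq0$. If the kernel of $q$ were irrational, then $q$ would tend to $0$ along the convergents of its continued fraction. Infinitely many of these have odd denominator, so $I(q)$ would be infinite. Hence $q$ is a translate of $rq_c$ for some $r>0$. If $r<1$ then $I(q)$ is infinite, and if $r>1$ then $|I(q)\cup T(q)|\leq1$.
\end{proof}

Thus a node is either a cusp node or positive definite. In the second case $T(q)$ is finite, and the stabilizer of $q$ in $\Gamma$ is trivial.

\begin{lem}\label{lem:finite}
The nodes are rational forms, and they fall into finitely many $\Gamma$-orbits.
\end{lem}
\begin{proof}
A node $q$ is determined by three points of $T(q)$ through rational linear equations. The $d$-th smallest value of $N_q$, counted with multiplicity, equals $1$ and is attained at least three times.

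A definite form is proportional to $|a-wb|^2$ for a unique $w=u+\sqrt{-1}\,y$ in the upper half plane. A fundamental domain of $\Gamma$ is the union of a compact set and three cusp sectors. In the sector at $\infty$, the form is proportional to
\[b^2+(a-ub)^2/y^2,\]
with $u$ bounded and $y$ large. In the same way, in the sector at any $c$ it is proportional to $q=q_c+p$, where $p\geq0$ and $p\to0$ toward the cusp.

Far enough in this sector, at least $d$ points of $T(q_c)$ have $1\leq N_q<2$, while $N_q\geq 2$ outside $T(q_c)\cup\{c\}$. Moreover $N_q(c)<1$ if $c\in\F$. Since $d\geq2$, the $d$-th smallest value of $N_q$ is attained only on $T(q_c)$. By strict convexity it is attained at most twice. So no multiple of $q$ is a node.

Modulo $\Gamma$, the definite nodes therefore lie over a compact subset of the upper half plane. Their scale is fixed by the $d$-th smallest value, so they lie in a compact set of definite forms. The sets $T(q)$ are then contained in one finite subset of $\F$, which leaves finitely many nodes.
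\end{proof}

\subsection{Sweeping the diagram}
Let $\alpha(q):=q(1,0)$. Its sign is the sign of $q$ at $\infty$. By Lemma \ref{lem:finite} the nodes have a common denominator, so the values of $\alpha$ on nodes form a well-ordered subset of $[0,\infty)$. The only node with $\alpha=0$ is $q_\infty$.

\begin{defn}[Birth of a cell]
For a cell $K$, let $C_K$ be the closed convex set of forms $q$ with $N_q\leq1$ on $K$ and $N_q\geq1$ on $\F\setminus K$. We say that $K$ is \emph{born at $q$} if $q$ minimizes $\alpha$ on $C_K$.
\end{defn}

\begin{lem}\label{lem:birth}
\begin{enumerate}
\item The cells at a node are cells.
\item All the cells at $q_\infty$ are born at $q_\infty$. At any other node $q$, exactly $j(q)+1$ cells are not born at $q$, and they are consecutive.
\item Every cell $K$ is born at exactly one form $q$. This form is a node, and $K$ is a cell at $q$.
\end{enumerate}
\end{lem}
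\begin{proof}
(1) Let $W$ be a window of a node $q$. Choose a closed arc of $\RP^1$ that contains $W$ in its interior and misses $T(q)\setminus W$. If $q$ is a cusp node, choose the arc to miss the kernel of $q$ too. Let $p$ be a form that is negative inside the arc and positive outside. For small $\eta>0$, the form $q+\eta p$ shows that $I(q)\cup W$ is a cell. This is clear if $q$ is definite. If $q$ is a cusp node, then $p+Cq$ is positive definite for some $C$. Thus $q+\eta p\geq(1-C\eta)q$, which takes care of the infinitely many points with $N_q\geq2$.

(2) Since $\F$ is dense, every form in a set $C_K$ is positive semidefinite. So $\alpha\geq 0$ on $C_K$, and by Lemma \ref{lem:cusp} equality can hold only at $q_\infty$. This proves the first assertion.

Let $q\neq q_\infty$ be a node. The point $\infty$ is neither in $T(q)$ nor an accumulation point of it. So it lies in the gap between two consecutive points $x,x'$ of $T(q)$. Exactly $j(q)+1$ windows contain $x$ or $x'$, and they are consecutive. For such a window, the arc in (1) can be chosen with $\infty$ in its interior. Then $\alpha(q+\eta p)<\alpha(q)$, and the cell is not born at $q$.

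Let $W$ be any other window, $K=I(q)\cup W$ and $w\in W$. Suppose that $q+p\in C_K$ and $\alpha(p)\leq0$. At the four cyclically ordered points $x,\infty,x',w$, the form $p$ is respectively $\geq0$, $\leq0$, $\geq0$, $\leq0$. The values of a binary quadratic form at four such points satisfy a linear relation whose coefficients are nonzero and alternate in sign. Hence $p=0$. So $K$ is born at $q$ and nowhere else.

(3) The set $C_K\cap\{\alpha\leq A\}$ is bounded, since its forms are nonnegative and bounded above at $(1,0)$ and at two points of $K$. Hence a minimizer $q$ exists. We have $I(q)\subset K\subset I(q)\cup T(q)$. Put $W=K\cap T(q)$, and let $q'$ be a form showing that $K$ is a cell. Then $q'-q$ is negative on $W$ and positive on $T(q)\setminus W$. So $W$ consists of consecutive points of $T(q)$.

If $q$ is degenerate, it is a cusp node by Lemma \ref{lem:cusp}, and $W$ is a window. Suppose that $q$ is definite. If $W=\emptyset$, or $W=T(q)$, or $|T(q)|\leq2$, then some form $p$ is negative on $W\cup\{\infty\}$ and positive on $T(q)\setminus W$. For small $\eta>0$, the form $q+\eta p\in C_K$ would contradict the minimality of $\alpha(q)$. So $q$ is a node and $W$ is a window. Uniqueness was proved in (2).
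\end{proof}

\subsection{Relation systems}
\begin{defn}[Relation system]
A \emph{relation system} over a commutative ring $\Lambda$ assigns to each node $q$ a free $\Lambda$-module $M_q$ of rank $j(q)+1$, and an element $m_{q,K}\in M_q$ to each cell $K$ at $q$. Let $R_q$ be the kernel of the map $K\mapsto m_{q,K}$ from the free module on the cells at $q$. We require that
\begin{enumerate}
\item any $j(q)+1$ consecutive elements $m_{q,K}$ form a basis of $M_q$;
\item $\gamma R_q=R_{\gamma q}$ for all $\gamma\in\Gamma$.
\end{enumerate}
Its \emph{module} $M$ is the quotient of the free $\Lambda$-module on all cells by $\sum_qR_q$. The group $\Gamma$ acts on $M$.
\end{defn}

No compatibility is imposed between nodes in different orbits.

\begin{prop}\label{prop:rank}
For every relation system, the natural map $M_{q_\infty}\to M$ is an isomorphism. In particular, $M$ is free of rank $n$.
\end{prop}
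\begin{proof}
Let $q\neq q_\infty$. By Lemma \ref{lem:birth}(2), the cells $K_0,\ldots,K_{j(q)}$ at $q$ that are not born at $q$ give a basis of $M_q$. Therefore $R_q$ is generated by elements
\begin{equation}\label{eq:rule}
K-\sum_{i=0}^{j(q)}c_{K,i}K_i,
\end{equation}
one for each cell $K$ born at $q$. By Lemma \ref{lem:birth}(3), every cell that is not at $q_\infty$ is the first term of exactly one element \eqref{eq:rule}. The other terms of that element are born at nodes with strictly smaller $\alpha$.

The values of $\alpha$ on nodes are well ordered, so these cells can be eliminated by induction. This identifies the quotient by all the elements \eqref{eq:rule} with the free module on the cells at $q_\infty$. Dividing by $R_{q_\infty}$ gives $M_{q_\infty}$, which has rank $d+1=n$.
\end{proof}

We fix $n$ consecutive cells at $q_\infty$ as a basis of $M$. A relation system then gives a representation $\Gamma\to\GL(n,\Lambda)$. By the proof above, each matrix entry is a fixed integer polynomial in finitely many coordinates of the $m_{q,K}$ with respect to bases of consecutive cells.

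\section{Integer points of $\mathcal{H}_n(S_{g,0})$}

In this section we deform the relation system of $\iota$ to an integral one, and then we double.

\subsection{Case for $S_{0,3}$}
\begin{lem}\label{lem:wedge}
Let $(e_i)_{i\in\Z}$ be a sequence, possibly periodic, in a free module $E$ of rank $j+1$. Suppose that any $j+1$ consecutive terms form a basis. Then the same holds for the sequence $\omega_i=e_i\wedge\cdots\wedge e_{i+j-1}$ in $\bigwedge^jE$.
\end{lem}
\begin{proof}
The matrix $(\omega_i\wedge e_{j+l})_{0\leq i,l\leq j}$ vanishes for $l<i$, and its diagonal entries generate $\bigwedge^{j+1}E$.
\end{proof}

\begin{lem}\label{lem:positive}
For $m\geq k$, the real $k\times m$ matrices with positive maximal minors form a connected open set. It contains an integer matrix whose minors on cyclically consecutive columns all equal $1$.
\end{lem}
\begin{proof}
The case $m=k$ is trivial. For $m>k$, the positive Grassmannian is parameterized by the positive values of a cluster of Pl\"ucker coordinates, which includes all the cyclically consecutive ones. Every Pl\"ucker coordinate is an integer Laurent polynomial in this cluster \cite{Sc06}. Set all the coordinates of the cluster equal to $1$, and normalize the first $k$ columns to be the identity. The entries of the resulting matrix are Pl\"ucker coordinates up to sign, so they are integers.
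\end{proof}

\begin{thm}\label{thm:pants}
Let $\chi_0,\chi_1,\chi_\infty$ be admissible with $\chi_0(1)=\chi_1(1)=0$. There is a Hitchin representation $\rho:\Gamma\to\SL(n,\Z)$ such that $\rho(\gamma_0)$, $\rho(\gamma_1)$ and $\sigma\rho(\gamma_\infty)$ have these characteristic polynomials.
\end{thm}
\begin{proof}
\textbf{The relation system of $\iota$.} For $x\in\F$, let $v_x=\gamma(0,1)$ if $x=\gamma\cdot0$, and let $v_x=\gamma(1,1)$ if $x=\gamma\cdot1$. This is well defined and equivariant. For a cell $K$, put
\[\xi_K:=\prod_{x\in K}v_x\in\Sym^d\R^2.\]
Let $q$ be a node and $j=j(q)$. For $x\in T(q)$, define $e_x\in(\Sym^j\R^2)^*$ by
\[e_x\big((a_1,b_1)\cdots(a_j,b_j)\big)=\prod_{i=1}^j(a_i-xb_i).\]
In a suitable basis, $e_x=(1,x,\ldots,x^j)$. Thus the $e_x$, in increasing order of $x$, are the columns of a matrix with positive maximal minors.

Identify $\bigwedge^j(\Sym^j\R^2)^*$ with $\Sym^j\R^2$. For every window $W$ we have
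\begin{equation}\label{eq:window}
\prod_{x\in W}v_x=c_W\bigwedge_{x\in W}e_x,\qquad c_W\neq0,
\end{equation}
since the product and the wedge both span the common kernel of the $e_x$ with $x\in W$. By Lemma \ref{lem:wedge}, the elements $m_{q,K}=\xi_K$ of
\[M_q=\Big(\prod_{x\in I(q)}v_x\Big)\Sym^j\R^2\]
form a relation system over $\R$. The equivariant map $M\to\Sym^d\R^2$, $K\mapsto\xi_K$, is an isomorphism by Proposition \ref{prop:rank}. So this system gives $\iota$.

\textbf{Deformation at the definite nodes.} Choose one node $q$ in each orbit of definite nodes. By Lemma \ref{lem:positive}, there is a real analytic path $(e_x(\tau))_{x\in T(q)}$, $\tau\in[0,1]$, of matrices with positive maximal minors, from $(e_x)$ to an integer matrix with cyclically consecutive minors $1$. Put
\[m_{q,I(q)\cup W}(\tau):=\operatorname{sign}(c_W)\,|c_W|^{1-\tau}\bigwedge_{x\in W}e_x(\tau).\]
By Lemma \ref{lem:wedge}, any $j+1$ consecutive elements form a basis, and a $\Z$-basis of $\bigwedge^j\Z^{j+1}$ when $\tau=1$. By \eqref{eq:window}, the relations at $\tau=0$ are those of $\iota$. We transport these data along the orbit of $q$, on which $\Gamma$ acts freely.

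\textbf{Deformation at the cusp nodes.} The cells at $q_c$ form a sequence $\gamma_c^iK$, $i\in\Z$. Let $f_c$ be a monic polynomial of degree $j(q_c)+1$ whose roots have product $1$. Put
\[M_{q_c}:=\Lambda[z]/(f_c),\qquad m_{q_c,\gamma_c^iK}:=z^i.\]
Consecutive powers of $z$ form a basis. The relations are invariant under $\gamma_c$, so they can be transported along the orbit of $q_c$. The relations of $\iota$ correspond to
\[\mathbf f=(f_0,f_1,f_\infty)=\big((z-1)^{d},\,(z-1)^{d},\,(z-\sigma)^n\big).\]

We obtain representations $\rho_{\tau,\mathbf f}$, defined for complex $\mathbf f$ as well. Their entries are analytic in $\tau$ and polynomial in the free coefficients of $\mathbf f$. If $\tau=1$ and $\mathbf f$ is integral, the image lies in $\GL(n,\Z)$.

\textbf{The boundary monodromy.} By Proposition \ref{prop:rank}, the characteristic polynomial of $\rho_{\tau,\mathbf f}(\gamma_\infty)$ is $f_\infty$. Let $c\in\{0,1\}$. For parameters near those of $\iota$, a fixed set of $d$ consecutive cells at $q_c$ remains independent in $M$. Then $M_{q_c}$ embeds in $M$, and $f_c$ divides the characteristic polynomial of $\rho_{\tau,\mathbf f}(\gamma_c)$. The remainder of this division is analytic in the parameters, so it vanishes identically. The characteristic polynomial is therefore
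\begin{equation}\label{eq:char}
(z-\lambda_c)f_c(z),\qquad\lambda_c=\det\rho_{\tau,\mathbf f}(\gamma_c).
\end{equation}
For fixed $\tau$, the number $\lambda_c$ is a polynomial in the free coefficients of $\mathbf f$ with no complex zero. So it depends only on $\tau$. It is real and nonzero with $\lambda_c(0)=1$, hence positive. Since $\lambda_c(1)$ is a unit of $\Z$, we get $\lambda_c(1)=1$.

\textbf{A path with loxodromic boundary.} Now take $f_c=\chi_c/(z-1)$ for $c=0,1$, and let $f_\infty$ have the roots of $\chi_\infty$ multiplied by $\sigma$. For $s\geq0$, define $\mathbf f^{(s)}$ by raising the modulus of every root to the power $s$ and keeping its sign. No root of $f_0$ or $f_1$ equals $1$. So there is $s_1\geq1$ such that, for $c=0,1$, no root of $f_c^{(s_1)}$ lies in the compact set $\lambda_c([0,1])\subset(0,\infty)$.

Follow $\rho_{\tau,\mathbf f^{(s)}}$ along the three segments
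\[(\tau,s):\quad(0,0)\longrightarrow(0,s_1)\longrightarrow(1,s_1)\longrightarrow(1,1),\]
and divide by the positive $n$-th root of the determinant. This is a path of representations into $\SL(n,\R)$ starting at $\iota$. By \eqref{eq:char}, all its other points have loxodromic boundary. By Lemma \ref{lem:open}, they are Hitchin. The endpoint is the required representation.
\end{proof}

\begin{example}
For $n=3$, the form $a^2/6+b^2/3$ is a node with $I=\{0\}$ and $T=\{-2,-1,1,2\}$. Give its four cells the vectors $(1,0),(1,1),(1,2),(0,1)$, up to sign. For $f_0=f_1=z^2-3z+1$ and $f_\infty=z^3-6z^2+5z-1$, the construction gives, in a suitable basis,
\[\rho(\gamma_0)=\begin{pmatrix}1&0&0\\9&-6&5\\34&-11&9\end{pmatrix},\qquad
\rho(\gamma_1\gamma_0)=\begin{pmatrix}0&0&1\\1&0&-6\\0&1&5\end{pmatrix}.\]
\end{example}

\subsection{Jacobi polynomials}
For integers $a_1,\ldots,a_n$, let $Y(a_1,\ldots,a_n)$ be the symmetric tridiagonal matrix with diagonal entries $a_i$ and with all entries next to the diagonal equal to $1$. We call its characteristic polynomial a \emph{Jacobi polynomial}.

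\begin{lem}\label{lem:unit}
A Jacobi polynomial $\chi$ has distinct real roots. The ring $\Z[z]/(\chi)$ has a unit whose values at the roots, taken in decreasing order, have the signs $+,-,+,\ldots$
\end{lem}
\begin{proof}
The characteristic polynomials $P_k$ of the upper left blocks satisfy
\[P_0=1,\qquad P_1=z-a_1,\qquad P_k=(z-a_k)P_{k-1}-P_{k-2}.\]
Thus $(P_n,P_{n-1})=(P_1,P_0)=\Z[z]$ as ideals, and $P_{n-1}$ is a unit modulo $P_n=\chi$. By Sturm's classical argument, the roots of $P_n$ are real and simple, and they are strictly interlaced by those of $P_{n-1}$. This gives the signs.
\end{proof}

\begin{lem}\label{lem:jacobi}
For every $n\geq3$ there are admissible Jacobi polynomials $\chi$ and $\psi$ of degree $n$ such that
\begin{enumerate}
\item $\chi(1)=0$;
\item the set of roots of $\psi$ is not invariant under inversion, and $\Z[z]/(\psi)$ has a totally positive unit $U$ that is multiplicatively independent of $z$.
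\end{enumerate}
\end{lem}
\begin{proof}
(1) We need a positive definite matrix $Y(a_1,\ldots,a_n)$ with determinant $1$ and with $1$ as an eigenvalue. For $n=3,4$, take $Y(1,3,1)$ and $Y(1,2,2,2)$. Given such a matrix $Y=Y(a_1,\ldots,a_n)$, put
\[D=\det Y(a_2,\ldots,a_n),\qquad Y'=Y(1,D+2,a_1,\ldots,a_n).\]
The lower right principal minors of $Y'$ are those of $Y$, followed by $2$ and $1$. So $Y'$ is positive definite with determinant $1$. Moreover
\[\det(Y'-\mathrm{Id})=-\det(Y-\mathrm{Id})=0.\]
This passes from $n$ to $n+2$.

(2) The matrix $Y=Y(1,2,\ldots,2)$ equals $LL^T$, where $L$ has ones on the diagonal and subdiagonal and zeros elsewhere. So its characteristic polynomial $\psi$ is admissible. We have $\tr Y=2n-1$ and $\tr Y^{-1}=n(n+1)/2$, and these differ for $n\geq3$.

By Dirichlet's theorem, the unit group of $\Z[z]/(\psi)$ has rank $\sum(\deg\phi-1)$, where $\phi$ runs over the irreducible factors of $\psi$. A factor of degree at most $2$ has positive roots with product $1$, so its set of roots is invariant under inversion. Hence some factor has degree at least $3$, and the rank is at least $2$. Take for $U$ the square of a unit independent of $z$.
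\end{proof}

\subsection{Case for $S_{g,0}$}
\begin{thm}[Main theorem]\label{thm:main}
For every $n\geq3$ and $g\geq2$, the moduli space $\mathcal{H}_n(S_{g,0})$ contains infinitely many integer points whose representations are Zariski dense.
\end{thm}
\begin{proof}
Apply Theorem \ref{thm:pants} with $\chi_0=\chi_1=\chi$ and $\chi_\infty=\psi$ from Lemma \ref{lem:jacobi}. Let $\rho$ be the resulting representation, and put $B=\sigma\rho(\gamma_\infty)$. Evaluating the units of Lemma \ref{lem:unit} at $\rho(\gamma_0)$, $\rho(\gamma_1)$ and $B$ gives alternating matrices $J_0,J_1,J_\infty\in\GL(n,\Z)$. For $k\in\Z$, Lemma \ref{lem:double} applied to
\[J_0,\quad J_1,\quad J_\infty U(B)^k\]
gives a Hitchin representation $\pi_1(S_{2,0})\to\SL(n,\Z)$.

Let $S_{g,0}\to S_{2,0}$ be the cyclic cover defined by the algebraic intersection number with $\gamma_0$ modulo $g-1$, and let $\rho_k$ be the pullback of this representation. It is Hitchin. The two pairs of pants lift homeomorphically and give a pants decomposition $\mathcal P$ of $S_{g,0}$. By Theorem \ref{thm:facts}(3) and Lemma \ref{lem:jacobi}(2), every $\rho_k$ is Zariski dense.

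Suppose that infinitely many $\rho_k$ lie in one orbit, say $[\rho_k]=[\rho_*\circ h_k]$ with $h_k\in\mathrm{Mod}(S_{g,0})$. The $\rho_k$-lengths of the curves of $\mathcal P$ do not depend on $k$. By Theorem \ref{thm:facts}(1) for $\rho_*$, there are $k\neq l$ such that $h_k$ and $h_l$ agree on every oriented curve of $\mathcal P$. Then $[\rho_k]=[\rho_l\circ h]$, where $h$ is a product of Dehn twists along $\mathcal P$.

Such an $h$ multiplies each gluing map by a power of the monodromy of its curve. An isomorphism between the two projective local systems is the identity on each pair of pants, because $\rho$ has trivial centralizer. Comparing the gluing maps along a lift of $\gamma_\infty$, we find that $U(B)^{k-l}$ is a scalar multiple of a power of $B$. Both matrices have positive eigenvalues and determinant $1$, so they are equal. This contradicts the choice of $U$.
\end{proof}

\section{Integer points of $\mathcal{AH}^t_n(S_{g,0})$}

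We now count the integer points by area. Let $\mathbb X=\SL(n,\R)/\mathrm{SO}(n)$, viewed as the space of Euclidean norms on $\R^n$ for which $\Z^n$ has covolume $1$.

\begin{defn}[Area]\label{defn:area}
The \emph{area} of a Hitchin representation $\rho$ is the infimum of the energies of the $\rho$-equivariant maps $\widetilde X\to\mathbb X$, as $X$ ranges over the hyperbolic structures on $S_{g,0}$. We denote by $\mathcal{AH}^t_n(S_{g,0})\subset\mathcal{H}_n(S_{g,0})$ the subset of area at most $t$, and by $N_{n,g}(t)$ the number of its integer points.
\end{defn}

\begin{remark}\label{rem:area}
For $n=3$, the infimum is attained at a unique $X$, the conformal structure of the Blaschke metric \cite{Lab07,Lof01}. The area is then uniformly comparable to the Blaschke area, and so to the Hilbert area used in \cite{Sun20}, by \cite[Proposition 3.4]{BH13}. Thus the theorem below holds for these two areas as well.
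\end{remark}

\begin{thm}\label{thm:count}
For every $n\geq3$ and $g\geq2$, there are $c,C>0$ such that, for large $t$,
\[N_{n,g}(t)\leq e^{C\sqrt t}\qquad\text{and}\qquad N_{3,g}(t)\geq e^{c\sqrt t}.\]
\end{thm}
\begin{proof}
The constants below depend only on $n$ and $g$, and they may change from line to line. Suppose that $A\in\GL(n,\Z)$ is diagonalizable over $\R$ and $A^2\neq \mathrm{Id}$. Then $\tr A^2>n$, and so $\tr A^2\geq n+1$. Hence
\begin{equation}\label{eq:gap}
\big\|(\log|\lambda_1(A)|,\ldots,\log|\lambda_n(A)|)\big\|\geq c.
\end{equation}

\textbf{The harmonic map.} Let $\rho$ be a Hitchin representation into $\SL(n,\Z)$ of area at most $t$. By Corlette's theorem \cite{Co88}, there are a hyperbolic structure $X$ and an equivariant harmonic map $f:\widetilde X\to\mathbb X$ of energy at most $2t$.

A closed geodesic of length $\ell\leq1$ has a collar of modulus at least $c/\ell$. By \eqref{eq:gap}, each core circle of this collar has an image of length at least $c$. So the collar carries energy at least $c/\ell$, and $\ell\geq c/t$. In particular, $X$ has diameter at most $Ct$.

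The Bochner inequality $\Delta|df|^2\geq-2|df|^2$ and the mean value inequality on unit balls of $\widetilde X$ give
\[|df|^2(x)\leq \frac{Ct}{\min\{1,\mathrm{inj}(x)\}}.\]
Thus $|df|\leq Ct$ everywhere, and $|df|\leq C\sqrt t$ on any fixed thick part.

\textbf{The pairs of pants.} Take a Bers pants decomposition of $X$. There are finitely many topological types of such decompositions. Each pair of pants has a base point $x_i$ and two generating loops of length at most $C$. By the Margulis lemma, these loops stay in a fixed thick part. So the two generators have operator norm at most $e^{C\sqrt t}$ for the norm $o_i=f(\tilde x_i)$.

If two consecutive successive minima of $\Z^n$ for $o_i$ had a larger ratio than this bound, the span of the shorter vectors would be invariant. This is excluded by Theorem \ref{thm:facts}(2). Hence, in a reduced basis of $\Z^n$, the point $o_i$ is within $C\sqrt t$ of the standard norm $o$, and the two generators have entries at most $e^{C\sqrt t}$. Altogether there are at most $e^{C\sqrt t}$ possibilities for these integer matrices.

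\textbf{The gluing maps.} Fix these matrices. Each pants curve is crossed once by an arc of length at most $Ct$ between the adjacent base points. After Dehn twists, we may assume that these arcs lie in fixed homotopy classes. The holonomies along them, written in the reduced bases, determine $\rho$.

Each of these holonomies is an element of $\GL(n,\Z)$ that conjugates one given loxodromic matrix to another and moves $o$ by at most $Ct^2$. Two choices differ by an element of the centralizer of the loxodromic matrix, whose vector of logarithms has norm at most $Ct^2$. By \eqref{eq:gap}, these vectors form a $c$-separated subgroup of $\R^n$, and each comes from at most $2^n$ matrices. So there are at most $Ct^{2n}$ choices for each curve. This proves the upper bound.

\textbf{The lower bound for $n=3$.} Long, Reid and Thistlethwaite \cite{LRT11} constructed a representation of the triangle group $\Delta=\Delta(3,3,4)$ into $\SL(3,\Z[k])$ with nonconstant character, whose specialization $\rho_k$ is Hitchin for every real $k$. The group $\Delta$ contains a surface group of genus $2$ with index $24$, and hence a surface group $H$ of genus $g$.

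For integers $k\geq2$, each fixed element of $H$ moves $o$ by $O(\log k)$ under $\rho_k$. Geodesic coning over a fixed triangulation gives an equivariant map with Lipschitz constant at most $C\log k$. So $\rho_k|_H$ has area at most $C(\log k)^2$.

By the uniqueness in Remark \ref{rem:area}, the conformal structure attached to $\rho_k|_H$ is pulled back from the rigid triangle orbifold. It does not depend on $k$. Hence $\rho_k|_H$ and $\rho_l|_H$ can only be related by one of the finitely many automorphisms of this Riemann surface. Some trace of $\rho_k|_H$ is a nonconstant polynomial in $k$, since every element of $\Delta$ has a power in $H$. Therefore each orbit contains $\rho_k|_H$ for a bounded number of $k$. Taking all $k\leq e^{c\sqrt t}$ proves the lower bound.
\end{proof}

\end{document}
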